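# Central polynomials of linear degree for matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit multilinear central polynomial of degree $4n-4$ for $n\times n$ matrices over any field of characteristic different from $2$. The best previous degree was $(n-1)^2+4$. This disproves, for every $n\ge 4$, Formanek's conjecture that the minimal degree is $(n^2+3n-2)/2$. We also raise the classical lower bound $2n$ to $\frac73n-1$. As an application we give explicit $\mathrm{SL}_m$-invariants of least possible degree in the algebra of $m$ generic matrices, answering a question of Reichstein and Vonessen.

## 1. Introduction

Throughout, $n\ge2$ and $K$ is a field. A *central polynomial* for $M_n(K)$ is a noncommutative polynomial without constant term whose values on $M_n(K)$ are scalar matrices, not all zero. Let $\mu(n)$ be the least degree of a central polynomial in characteristic $0$. By linearization, this degree is attained by a multilinear polynomial.

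### Previous results

Kaplansky asked in 1956 whether central polynomials exist. Formanek [F1] and Razmyslov [Ra] constructed them, and they became a basic tool in the theory of rings with polynomial identities. Formanek's polynomial has degree $n^2$.

It is classical that $\mu(2)=4$. Drensky and Kasparian [DK1, DK2] proved $\mu(3)=8$, and Drensky and Piacentini Cattaneo [DP] proved $\mu(4)\le13$. For general $n\ge3$, the best bounds known to me are
$$2n\le\mu(n)\le (n-1)^2+4 .$$
The lower bound is the classical staircase argument, and the upper bound is due to Drensky [D].

Formanek [F3] conjectured that
$$\mu(n)=\tfrac12(n^2+3n-2).$$
The conjecture was open for all $n\geq4$. Drensky and Kostadinov [DKo] recently surveyed the problem. They showed that $M_4$ has no central polynomial of degree at most $12$ in two variables, and noted that the case of more variables was unresolved.

### New results

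Take the $4n-1$ noncommuting variables
$$x_1,\dots,x_n,\quad z_1,\dots,z_n,\quad u_1,\dots,u_{2n-1},$$
in this order. Call a word *admissible* if it uses each variable exactly once and, with indices ignored, has the form
$$(z\,u\cdots u\,x)(z\,u\cdots u\,x)\cdots(z\,u\cdots u\,x).$$
There are $n$ factors, and the strings of $u$'s may be empty. Such a word $w$ is a permutation of the variables, so it has a sign. Define
$$E(x;z;u)=\sum_{w\text{ admissible}}\operatorname{sgn}(w)\,w,\qquad C=E\big|_{x_n=z_n=u_{2n-1}=1}.$$
The polynomial $C$ has integer coefficients and is multilinear of degree $4n-4$. For $n=2$ it is
$$\pm2\bigl([x_1,z_1][u_1,u_2]+[u_1,u_2][x_1,z_1]\bigr),$$
a multiple of the classical central polynomial.

**Theorem 1.** *If $\operatorname{char}K\ne2$, then $C$ is a central polynomial for $M_n(K)$.*

**Theorem 2.** *Over any field, a multilinear central polynomial for $M_n(K)$ has degree at least $\frac73n-1$.*

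Hence the minimal degree grows linearly:
$$\tfrac73n-1\ \le\ \mu(n)\ \le\ 4n-4 .$$
Since $\frac12(n^2+3n-2)-(4n-4)=\frac12(n-2)(n-3)$, **Formanek's conjecture is false for every $n\ge4$.** In particular, $M_4$ has a central polynomial of degree $12$.

| $n$ | 2 | 3 | 4 | 5 | 10 | 100 |
|---|---|---|---|---|---|---|
| previous upper bound | 4 | 8 | 13 | 20 | 85 | 9805 |
| conjectured minimum | 4 | 8 | 13 | 19 | 64 | 5149 |
| degree of $C$ | 4 | 8 | 12 | 16 | 36 | 396 |

In Section 3 we show that $C$ absorbs traces. We also obtain swap polynomials of degree $4n-4$ and two-variable central polynomials of degree $O(n\log n)$.

Our last theorem concerns the algebra $G_{m,n}$ generated by $m$ generic $n\times n$ matrices, on which $\mathrm{GL}_m$ acts by linear substitution of the generators. Reichstein and Vonessen [RV] determined the growth of the space of $\mathrm{SL}_m$-invariant central polynomials. For $2n\le m\le n^2-2$, they asked for an explicit expression for any nonconstant element of $(G_{m,n})^{\mathrm{SL}_m}$ [RV, §10].

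**Theorem 3.** *Let $\operatorname{char}K=0$ and $2n-2\le m\le n^2$. The polynomial $Q_m(y_1,\dots,y_m)$ defined in (5) below is an $\mathrm{SL}_m$-invariant central polynomial for $M_n(K)$, homogeneous of degree $2m$. No nonconstant central element of $(G_{m,n})^{\mathrm{SL}_m}$ has smaller degree. If $m\ge2n$, no nonconstant element of $(G_{m,n})^{\mathrm{SL}_m}$ has smaller degree.*

### Method and credit

Let $s_k=\sum_{\sigma\in S_k}\operatorname{sgn}(\sigma)\,y_{\sigma(1)}\cdots y_{\sigma(k)}$ be the standard polynomial. The only outside result needed for Theorem 1 is the following.

**Amitsur–Levitzki theorem** [AL]. *For every commutative ring $R$, the polynomial $s_{2r}$, and hence also $s_{2r+1}$, vanishes on $M_r(R)$.*

We apply it with $r=2n-1$, inside $M_2(M_n)$. The interpretation of $s_k$ through Eulerian trails is due to Swan [Sw]. Szigeti, Tuza and Révész [STR] showed that signed sums over the Eulerian trails of a graph with $k$ vertices and at least $2kn$ edges are identities of $M_n$. Our $E$ is such a sum for a graph with two vertices and $4n-1$ edges, one edge below that threshold. The new observation is that this sum is central.

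Section 4 uses evaluations on diagonal matrices and matrix units, in the spirit of [F1]. Section 5 uses matrices with Grassmann entries, as in Rosset [Ro].

## 2. Proof of Theorem 1

**Proposition 4.** *Let $R$ be a commutative ring. All values of $E$ on $M_n(R)$ are scalar matrices. Moreover, for all arguments and all $a$ in $M_n(R)$,*
$$E(x_1a,\dots,x_na;\,z;\,u)=\det(a)\,E(x;z;u).\tag{1}$$

*Proof.* Put
$$\hat x_i=\begin{pmatrix}0&x_i\\0&0\end{pmatrix},\qquad \hat z_i=\begin{pmatrix}0&0\\z_i&0\end{pmatrix},\qquad \hat u_j=\begin{pmatrix}u_j&0\\0&0\end{pmatrix}.$$
The orderings of these block matrices that contribute to the lower right block of their product are exactly the admissible ones. So $E$ is the lower right block of $s_{4n-1}(\hat x,\hat z,\hat u)$.

By multilinearity, we may assume that all arguments of $E$ are matrix units. The hatted matrices are then matrix units of $M_{2n}(R)$. Index its rows and columns by $1,\dots,n,1',\dots,n'$, and regard these matrix units as the $4n-1$ labelled edges of a directed graph:

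- $x_i=e_{pq}$ gives an edge $p\to q'$;
- $z_i=e_{pq}$ gives an edge $p'\to q$;
- $u_j=e_{pq}$ gives an edge $p\to q$.

The $(p,q)$ entry of $E$ is the signed number of Eulerian trails from $p'$ to $q'$, that is, of walks using each edge exactly once.

*Claim. If $E\ne0$, then each primed vertex has exactly one incoming and one outgoing edge.*

Suppose that a primed vertex $v$ has no incoming edge. Any edge leaving $v$ must then come first in every Eulerian trail. There are three cases.

- If at least two edges leave $v$, there is no Eulerian trail.
- If exactly one edge $\epsilon$ leaves $v$, then $s_{4n-1}=\pm\,\epsilon\cdot s_{4n-2}(\text{the other edges})$. The other edges avoid $v$, so they lie in a copy of $M_{2n-1}(R)$, on which $s_{4n-2}$ vanishes.
- If no edge leaves $v$, all edges lie in a copy of $M_{2n-1}(R)$, on which $s_{4n-1}$ vanishes.

In every case $E=0$. So if $E\ne0$, each of the $n$ primed vertices has an incoming edge. Only $n$ edges end at primed vertices, so each has exactly one. The argument for outgoing edges is symmetric. This proves the claim.

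Assume $E\neq0$. By the claim, in-degree and out-degree agree at $p'$, so an Eulerian trail starting at $p'$ also ends there. Thus $E$ is diagonal.

A closed Eulerian trail visits each primed vertex exactly once. Cyclic rotation therefore gives a bijection between the trails based at $p'$ and those based at $q'$. It preserves signs, because a cyclic permutation of $4n-1$ objects is even. So all diagonal entries of $E$ are equal, and $E$ is scalar.

To prove (1), first let $a$ be diagonal and the other arguments matrix units. Replacing $x_i=e_{pq}$ by $x_ia$ multiplies it by $a_{qq}$. If $E(x;z;u)=0$, both sides of (1) vanish. Otherwise, by the claim, the column indices of $x_1,\dots,x_n$ are a permutation of $1,\dots,n$, and the total factor is $\det a$.

By multilinearity, (1) holds whenever $a$ is diagonal. Over $\mathbb C$ it follows by conjugation for diagonalizable $a$, and by density for all $a$. It is therefore an identity of polynomials with integer coefficients in the matrix entries, and holds over every $R$. ∎

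**Proposition 5.** *The polynomial $C$ takes the value $\pm2^{n-1}I$ on a tuple of matrix units.*

*Proof.* Substitute
$$\begin{aligned}
(x_1,\dots,x_{n-1})&=(e_{11},\dots,e_{n-1,n-1}),\\
(z_1,\dots,z_{n-1})&=(e_{n1},e_{22},\dots,e_{n-1,n-1}),\\
(u_1,\dots,u_{2n-2})&=(e_{11},\dots,e_{n-1,n-1},\ e_{12},e_{23},\dots,e_{n-1,n}).
\end{aligned}$$
Expand each of $x_n,z_n,u_{2n-1}$ as $I=\sum_j e_{jj}$. Since $E$ is alternating in the $x$'s and in the $u$'s, only $x_n=e_{nn}$ and $u_{2n-1}=e_{nn}$ contribute. By the claim above, the vertex $1'$ needs an outgoing edge, so only $z_n=e_{11}$ contributes.

The resulting graph consists of:

- the long cycle $n'\to1\to2\to\cdots\to n\to n'$;
- a loop at each of $1,\dots,n$;
- a two-cycle $i\to i'\to i$ for each $i<n$.

An Eulerian trail from $n'$ goes once around the long cycle. At each $i<n$ it must traverse the loop and the two-cycle, in either order, before moving on. At $n$ it traverses the loop. So there are $2^{n-1}$ trails. Changing the order at one vertex moves one edge past two others, which is an even permutation. All the trails therefore have the same sign. ∎

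Propositions 4 and 5 prove Theorem 1.

## 3. Traces, swaps, and few variables

In this section $\operatorname{char}K=0$. The *trace ring* $T_{m,n}$ is obtained from $G_{m,n}$ by adjoining the traces of all its elements. The usual way to absorb traces, due to Razmyslov, uses polynomials alternating in $n^2$ variables. Identity (1) does it in linear degree.

**Corollary 6.** *For every $k$, the function $\operatorname{tr}(y_1)\cdots\operatorname{tr}(y_k)\,C$ on $M_n(K)$ is given by a multilinear noncommutative polynomial of degree $4n-4+k$. Hence every value $c$ of $C$ on $G_{m,n}$ satisfies $c\,T_{m,n}\subseteq G_{m,n}$.*

*Proof.* In (1), put $x_n=z_n=u_{2n-1}=1$ and $a=(1+\tau_1y_1)\cdots(1+\tau_ky_k)$, where the $\tau_i$ are commuting scalar variables. Compare the coefficients of $\tau_1\cdots\tau_k$. ∎

A *swap polynomial* is a tensor $\sum a_i\otimes b_i$ of noncommutative polynomials whose values in $M_n\otimes M_n$ are scalar multiples of the flip $\sum e_{pq}\otimes e_{qp}$, not all zero. Procesi [P] constructs such tensors in degree about $2n^2$.

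**Corollary 7.** *There is a swap polynomial for $M_n(K)$ of total degree $4n-4$.*

*Proof.* Corollary 6 with $k=1$ gives $\sum a_i\,y\,b_i=\operatorname{tr}(y)\,C$, with $\deg a_i+\deg b_i=4n-4$. The linear isomorphism $M_n\otimes M_n\to\operatorname{End}(M_n)$ that sends $a\otimes b$ to $y\mapsto ayb$ sends the flip to $y\mapsto\operatorname{tr}(y)I$. So $\sum a_i\otimes b_i$ is a swap polynomial. ∎

**Corollary 8.** *For every $g\ge2$, the algebra $M_n(K)$ has a central polynomial in $g$ variables of degree $8(n-1)\lceil\log_g n\rceil$.*

*Proof.* Klep and Špenko [KŠ] proved that if $g^{2r}\ge n^2$, there are $g$ matrices whose words of length $2r$ span $M_n(K)$. Take $r=\lceil\log_g n\rceil$. Since $C$ is multilinear and is not an identity, it is nonzero on some tuple of these words. Substitute the corresponding words in $g$ variables into $C$. ∎

Thus, for large $n$, Formanek's conjectured minimum fails even for polynomials in two variables.

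## 4. Proof of Theorem 2

We use one classical fact.

$(\ast)$ *A nonzero multilinear polynomial of degree $1$, $2$ or $3$ takes a nonscalar value on $M_2(K)$.*

To see this, choose a monomial with nonzero coefficient and substitute $(e_{12})$, $(e_{11},e_{12})$ or $(e_{11},e_{12},e_{22})$ for its variables, in order. All other monomials vanish, so the value is a nonzero multiple of $e_{12}$. This proves Theorem 2 for $n=2$. Assume from now on that $n\ge3$.

Let $f$ be a multilinear central polynomial of degree $d$. Among the tuples of matrix units on which $f$ is nonzero, choose one with the fewest off-diagonal units. After renumbering the variables, let the off-diagonal units be the first $e$ arguments $a_1,\dots,a_e$, and put $\ell=d-e$. By minimality and multilinearity,
$$f\text{ vanishes whenever more than }\ell\text{ of its arguments are diagonal matrices.}\tag{2}$$
Let $D$ be the space of diagonal matrices. The multilinear function
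$$P(t_1,\dots,t_\ell)=f(a_1,\dots,a_e,t_1,\dots,t_\ell),\qquad t_r\in D,$$
is not zero.

Let $\Gamma$ be the directed graph on $\{1,\dots,n\}$ with edges $a_1,\dots,a_e$. The chosen value of $f$ is a nonzero scalar, so each vertex is the base of a closed trail using all $d$ chosen units. Hence $\Gamma$ is connected, and at each vertex the in-degree equals the out-degree. Call this common value the *degree* of the vertex.

Call an edge *thin* if both of its ends have degree $1$. For an edge $\epsilon\colon i\to j$, put $D_\epsilon=\{t\in D: t_{ii}=t_{jj}\}$.

**Lemma 9.** *Suppose $P(t_1,\dots,t_\ell)\ne0$, and let $\epsilon$ be an edge of $\Gamma$.*

(a) *At least one $t_r$ lies outside $D_\epsilon$.*

(b) *If $\epsilon$ is thin, then $t_r\notin D_\epsilon$ for at least two indices $r$.*

*Proof.* We may assume $\epsilon=a_1=e_{ij}$.

(a) Suppose all $t_r$ lie in $D_\epsilon$, so that $[e_{ij},t_r]=0$. Apply the derivation $[e_{ij},\,\cdot\,]$ to the scalar matrix $f(e_{jj},a_2,\dots,a_e,t_1,\dots,t_\ell)$. Since $[e_{ij},e_{jj}]=e_{ij}$, we get
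$$0=P(t_1,\dots,t_\ell)+\sum_{r=2}^e f(e_{jj},a_2,\dots,[e_{ij},a_r],\dots,a_e,t_1,\dots,t_\ell).$$
Every term of the sum vanishes by (2). This is a contradiction.

(b) Suppose, after renumbering, that $t_2,\dots,t_\ell\in D_\epsilon$. Since $D=Ke_{ii}\oplus D_\epsilon$, part (a) lets us assume $t_1=e_{ii}$.

Let $p\to i$ be the unique edge into $i$, and let $j\to q$ be the unique edge out of $j$. Then $p,q\notin\{i,j\}$, since otherwise $\{i,j\}$ would be a component of $\Gamma$, whereas $n\geq3$.

Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard column vectors. Let $W$ be the span of $\mathbf e_i,\mathbf e_j$, and let $W'$ be the span of the others. For $x,y\in\operatorname{End}(W)\subset M_n(K)$ and $v,w\in W$, replace four arguments of $f$ as follows:
$$e_{ij}\mapsto x,\qquad t_1\mapsto y,\qquad e_{jq}\mapsto v\,\mathbf e_q^{\mathsf T},\qquad e_{pi}\mapsto \mathbf e_p\,w^{\mathsf T}.$$
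Every other argument is block diagonal for $W\oplus W'$ and acts on $W$ as a scalar. For the remaining edges, that scalar is zero.

Consider the $(W,W)$ block of a monomial of $f$. It vanishes unless $v\,\mathbf e_q^{\mathsf T}$ precedes $\mathbf e_pw^{\mathsf T}$ with neither $x$ nor $y$ between them. In that case it is a product of $x$, $y$ and $vw^{\mathsf T}$ in some order, times a constant independent of $x,y,v,w$.

So the $(W,W)$ block of $f$ equals $g(x,y,vw^{\mathsf T})$ for a multilinear polynomial $g$ of degree $3$. This block is always scalar, and the matrices $vw^{\mathsf T}$ span $\operatorname{End}(W)$. Hence $g$ takes only scalar values on $\operatorname{End}(W)\cong M_2(K)$. The original arguments show that $g\ne0$. This contradicts $(\ast)$. ∎

Let $T$ be a spanning tree of the undirected graph underlying $\Gamma$, and let $b$ be the number of thin edges in $T$. For $\epsilon\in T$, let $h_\epsilon\in D$ be the indicator function of one component of $T\setminus\{\epsilon\}$. The matrices $h_\epsilon$ together with $I$ form a basis of $D$. For each $\epsilon\in T$, the only basis element outside $D_\epsilon$ is $h_\epsilon$.

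The function $P$ is nonzero on some tuple of basis elements. By Lemma 9, each $h_\epsilon$ occurs in this tuple, and it occurs at least twice if $\epsilon$ is thin. Therefore
$$d=e+\ell\ \ge\ e+n-1+b.\tag{3}$$

If every vertex has degree $1$, then $\Gamma$ is an $n$-cycle and $b=n-1$. So $d\ge3n-2\ge\frac73n-1$.

Otherwise the thin edges contain no cycle, since such a cycle would be a component of $\Gamma$. We may then choose $T$ to contain all thin edges. Let $k$ be the number of vertices of degree $1$. Summing degrees gives $e\ge k+2(n-k)$, so $k\ge2n-e$.

Exactly $k$ edges start at vertices of degree $1$, and exactly $e-k$ edges end at the other vertices. Hence
$$b\ \ge\ k-(e-k)\ \ge\ 4n-3e.$$
Since $b\ge0$, this gives $3b\ge4n-3e$, that is, $e+b\ge\frac43n$. Now (3) gives $d\ge\frac73n-1$. ∎

## 5. Explicit $\mathrm{SL}_m$-invariants

In this section $\operatorname{char}K=0$. For elements $X,Z,U$ of any ring, put
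$$\mathcal E(X,Z,U)=\sum_{\substack{k_1+\dots+k_n=2n-1\\ k_i\ge0}}(ZU^{k_1}X)(ZU^{k_2}X)\cdots(ZU^{k_n}X).\tag{4}$$
Let $\Lambda$ be the exterior algebra on generators $\alpha,\beta,\gamma,\xi_1,\dots,\xi_m,\zeta_1,\dots,\zeta_m$. In the ordinary tensor product $\Lambda\otimes K\langle y_1,\dots,y_m\rangle$, set
$$X=\sum_i\xi_iy_i,\qquad Z=\sum_i\zeta_iy_i.$$
With square brackets denoting extraction of a coefficient, define
$$Q_m=[\alpha\beta\gamma\,\xi_1\zeta_1\cdots\xi_m\zeta_m]\ \ \mathcal E\bigl((X+\alpha)\exp(XZ),\ Z+\beta,\ X+Z+\gamma\bigr).\tag{5}$$
The exponential is a finite sum. So $Q_m$ is a polynomial with rational coefficients, homogeneous of degree $2m$.

A linear substitution $g\in\mathrm{GL}_m$ of the $y_i$ has the same effect on $X$ and $Z$ as the transposed substitution of both the $\xi_i$ and the $\zeta_i$. It therefore multiplies $Q_m$ by $\det(g)^2$. Thus $Q_m$ is $\mathrm{SL}_m$-invariant. To prove that it is a central polynomial, we may take $K=\mathbb C$.

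### A formula for $\mathcal E$ on odd matrices

Write $\Lambda=\Lambda_0\oplus\Lambda_1$ for the decomposition into even and odd parts. The subring $\Lambda_0$ is central. Call a matrix *even* or *odd* if all its entries are. We have $\operatorname{tr}(AB)=\operatorname{tr}(BA)$ if $A$ or $B$ is even, and $\operatorname{tr}(AB)=-\operatorname{tr}(BA)$ if both are odd.

For now let $X,Z,U$ be arbitrary odd $n\times n$ matrices. Write $X=\sum\theta_jx_j$, $Z=\sum\eta_jz_j$ and $U=\sum\omega_ju_j$, with coefficients in $\Lambda_1$ and $x_j,z_j,u_j\in M_n(\Lambda_0)$. Expanding (4) and reordering the odd coefficients gives
$$\mathcal E(X,Z,U)=\sum_{H,J,L}\theta_H\,\eta_J\,\omega_L\;E(x_H;z_J;u_L).$$
Here $H,J,L$ run over increasing index sequences of lengths $n,n,2n-1$. By Proposition 4 over the ring $\Lambda_0$, the matrix $\mathcal E(X,Z,U)$ is scalar, and
$$\mathcal E(Xa,Z,U)=\det(a)\,\mathcal E(X,Z,U)\quad\text{for every even matrix }a.\tag{6}$$
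In particular, all values of $Q_m$ on $M_n(\mathbb C)$ are scalar.

Let $dv$ denote the unitarily invariant probability measure on the unit sphere of $\mathbb C^n$.

**Lemma 10.** *For odd matrices $X,Z,U$,*
$$\mathcal E(X,Z,U+\gamma)-\mathcal E(X,Z,U)=\kappa\,\gamma\int (v^*XZv)^n\,(v^*U^2v)^{n-1}\,dv\cdot I,$$
*where $\kappa=\binom{3n-2}{2n-1}\binom{2n-1}{n}$.*

*Proof.* Let $s,t$ be commuting variables, and put $B=XZ$ and $R=(1-sB)^{-1}$. Both matrices are even.

Consider all words with $n$ letters $B$ and $2n-1$ letters $U$. Their traces are invariant under rotation, because $2n-1$ is odd. So the words with $B$ in a prescribed position contribute the fraction $n/(3n-1)$ of the sum of all these traces. The words with $U$ in a prescribed position contribute the fraction $(2n-1)/(3n-1)$.

The words beginning with $B$ contribute $\operatorname{tr}\mathcal E(X,Z,U)$, as one sees by moving the last $X$ in (4) to the front. The words ending with $U$ contribute $[s^n]\operatorname{tr}\bigl((RU)^{2n-1}\bigr)$. Since $\mathcal E$ is scalar,
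$$\mathcal E(X,Z,U)=\frac1{2n-1}\,[s^n]\operatorname{tr}\bigl((RU)^{2n-1}\bigr)\cdot I.$$
Replace $U$ by $U+\gamma$. Using $\gamma^2=0$ and rotation invariance, we obtain
$$\mathcal E(X,Z,U+\gamma)-\mathcal E(X,Z,U)=\gamma\,[s^n]\operatorname{tr}\bigl(R(RU)^{2n-2}\bigr)\cdot I.\tag{7}$$

The matrix $N=(RU)^2$ is the square of an odd matrix, so $\operatorname{tr}N^k=0$ for all $k\ge1$. Its characteristic polynomial is therefore $t^n$, and
$$(-N)^{n-1}=\operatorname{adj}N=\operatorname{adj}(URU)\operatorname{adj}(R).$$
It follows that
$$\operatorname{tr}(RN^{n-1})=(-1)^{n-1}\det(R)\operatorname{tr}\operatorname{adj}(URU)=[t^{n-1}]\,\det(R)\det(1-tURU).$$
Moving one $U$ around the trace gives $\operatorname{tr}\bigl((URU)^k\bigr)=-\operatorname{tr}\bigl((RU^2)^k\bigr)$ for $k\geq1$. By the identity $\log\det=\operatorname{tr}\log$, we get $\det(1-tURU)=\det(1-tRU^2)^{-1}$. Hence
$$\operatorname{tr}\bigl(R(RU)^{2n-2}\bigr)=[t^{n-1}]\det(1-sB-tU^2)^{-1}.\tag{8}$$

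Finally, the part of $\det(1-M)^{-1}$ of degree $k$ in $M$ is
$$\operatorname{tr}\operatorname{Sym}^k(M)=\binom{n+k-1}{k}\int(v^*Mv)^k\,dv.$$
For complex $M$, this follows from Schur's lemma applied to $\int v^{\otimes k}(v^{\otimes k})^*\,dv$. It is a polynomial identity in the entries of $M$, so it also holds for $M=sB+tU^2$. Take $k=2n-1$, extract the coefficient of $s^nt^{n-1}$, and use (7) and (8). ∎

### Proof of Theorem 3

It remains to show that $Q_m$ is not an identity and that its degree is minimal.

Choose Hermitian matrices $y_1,\dots,y_m$ with $\operatorname{tr}(y_iy_j)=\delta_{ij}$, of which the first $2n-2$ are
$$\frac{e_{1j}+e_{j1}}{\sqrt2},\qquad \frac{\sqrt{-1}\,(e_{1j}-e_{j1})}{\sqrt2}\qquad(2\le j\le n).$$
This is possible because $2n-2\le m\le n^2$. Let $X=\sum\xi_iy_i$, $Z=\sum\zeta_iy_i$ and $U=X+Z$. Then
$$\det\exp(XZ)=\exp\operatorname{tr}(XZ)=\prod_i(1+\xi_i\zeta_i).$$
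By (6) and Lemma 10, the scalar $Q_m(y)$ is $\kappa$ times the coefficient of $\alpha\beta\,\xi_1\zeta_1\cdots\xi_m\zeta_m$ in
$$\prod_i(1+\xi_i\zeta_i)\int\bigl(v^*(X+\alpha)(Z+\beta)v\bigr)^n\,(v^*U^2v)^{n-1}\,dv.\tag{9}$$

Fix $v$, and write all matrices in an orthonormal basis whose first vector is $v$. Since odd elements square to zero,
$$\bigl(v^*(X+\alpha)(Z+\beta)v\bigr)^n=n!\,(X_{11}+\alpha)(Z_{11}+\beta)\prod_{j\ge2}X_{1j}Z_{j1},$$
$$(v^*U^2v)^{n-1}=(n-1)!\prod_{j\ge2}U_{1j}U_{j1}.$$
Also $X_{1j}Z_{j1}U_{1j}U_{j1}=-X_{1j}X_{j1}Z_{1j}Z_{j1}$. So the coefficient of $\alpha\beta$ in the integrand is
$$(-1)^{n-1}n!\,(n-1)!\ \prod_{j\ge2}X_{1j}X_{j1}\ \prod_{j\ge2}Z_{1j}Z_{j1}.$$

The two products are $\sum_Sp_S(v)\xi_S$ and $\sum_Sp_S(v)\zeta_S$. Here $S$ runs over the subsets of $\{1,\dots,m\}$ of size $2n-2$, and $p_S(v)$ is the determinant with rows
$$\bigl((y_i)_{12},(y_i)_{21},\dots,(y_i)_{1n},(y_i)_{n1}\bigr),\qquad i\in S.$$
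Equivalently, $p_S(v)=[\xi_S]\,(v^*X^2v)^{n-1}/(n-1)!$, so $p_S$ is a continuous function of $v$ alone. Since the $y_i$ are Hermitian, complex conjugation interchanges $n-1$ pairs of columns of this determinant. Thus $(-1)^{n-1}p_S^2=|p_S|^2$.

A term $\xi_S\zeta_{S'}$ contributes to the required coefficient of (9) only if $S=S'$. In that case $\xi_S\zeta_S=\pm\prod_{i\in S}\xi_i\zeta_i$, with a sign depending only on $n$. We conclude that
$$Q_m(y)=\pm\,\kappa\,n!\,(n-1)!\sum_S\int|p_S(v)|^2\,dv\cdot I.$$
For $S=\{1,\dots,2n-2\}$ and $v$ the first standard basis vector, $p_S(v)\ne0$ by our choice of the $y_i$. Hence $Q_m(y)\ne0$, and $Q_m$ is a central polynomial.

For minimality, recall that homogeneous $\mathrm{SL}_m$-invariants have degree divisible by $m$ [RV, Remark 9.2]. In the free algebra, the invariants of degree $m$ are the multiples of $s_m$. By complete reducibility, the same holds in its quotient $G_{m,n}$. If $m\ge2n$, then $s_m=0$ in $G_{m,n}$. If $m<2n$, then $s_m$ is not a central polynomial, by Theorem 2. This proves both minimality statements. ∎

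For $m=2n-2$, the polynomial $Q_m$ has degree $4n-4$ and is quadratic in each variable. It is an analogue, for every $n$, of the central polynomial $[y_1,y_2]^2$ for $M_2$. For $m=n^2$, Theorem 3 and [RV, Proposition 8.1] recover Formanek's result [F2] that the square of the discriminant lies in $G_{n^2,n}$.

## 6. What remains open

We have determined the order of growth of $\mu(n)$, but not its exact value for $n\ge4$. The bound $4n-4$ is sharp for $n=2$ and $n=3$, and it is natural to ask whether it is always sharp. In characteristic $2$ the value in Proposition 5 vanishes, and we do not know whether multilinear central polynomials of linear degree exist there.
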